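\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,dsfont}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\norm}[1]{\|#1\|}
\def\supp{\mathop{\mathrm{supp}}\nolimits}
\def\Op{\mathop{\mathrm{Op}}\nolimits}
\def\Ran{\mathop{\mathrm{Ran}}\nolimits}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\cS{{\mathcal{S}}}
\def\cP{{\mathcal{P}}}
\def\cH{{\mathcal{H}}}
\def\one{{\mathds{1}}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\ep{{\varepsilon}}
\def\bchi{{\overline\chi}}

\title{Asymptotic completeness for three-body Schr\"odinger equations with time-periodic short-range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
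We prove asymptotic completeness for three quantum particles in $\R^d$, $d\ge2$, interacting through smooth time-periodic pair potentials which are symbols of order $-\mu$ for some $\mu>1$. No smallness and no spectral condition on the subsystems is assumed. For such potentials, this settles the three-body case of a problem left open in \cite{Ada,Ski}. The proof pairs a rough smoothing estimate for the interacting flow with an improved one for the free flow, following the perturbation method of \cite{BoMi,Miz}.
\end{abstract}

\footnotetext{2020 \textit{Mathematics Subject Classification}. Primary 81U10; Secondary 35Q41, 35P25.}
\footnotetext{\textit{Key words and phrases}. asymptotic completeness, three-body problem, time-periodic potential, smoothing estimate}

\section{Introduction}
We study the long-time behavior of solutions to the Schr\"odinger equation
\begin{align}
\label{equation}
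i\partial_tu=H(t)u,\qquad H(t)=-\Delta+\sum_{a\in\cP}V_a(t,x^a),
\end{align}
for three particles of arbitrary finite masses in $\R^d$, with the center of mass removed. Here $x\in X=\R^{2d}$ and $\cP$ is the set of the three pairs. For $a\in\cP$, $x=(x^a,x_a)\in\R^d\times\R^d$ are orthogonal Jacobi coordinates, $x^a$ being proportional to the relative position of the pair. For $a\neq b$ one has
\begin{align}
\label{Jacobi}
x^b=\alpha_{ab}x^a+\beta_{ab}x_a,\qquad \alpha_{ab}^2+\beta_{ab}^2=1,\quad \alpha_{ab}\beta_{ab}\neq0,
\end{align}
and the same relation holds for the dual variables $\xi$. The standard example is a system with static pair potentials $v_a$ in a periodic electric field of mean zero (the AC Stark model). In a moving frame it becomes \eqref{equation} with $V_a(t,y)=v_a(y+c_a(t))$ and $c_a$ periodic.

We begin with what is known. For the free equation on $\R^d$, $d\ge2$, one has the global smoothing effect
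\begin{align}
\label{free}
\norm{\<y\>^{-s}(-\Delta)^{1/4}e^{it\Delta}f}_{L^2(\R^{1+d})}\le C\norm{f}_{L^2(\R^d)},\qquad s>1/2
\end{align}
(see \cite{BeKl,Chi}). Through Kato's theory \cite{Kat}, estimates of this type govern scattering by short-range potentials, that is, those of size $O(|y|^{-\mu})$ with $\mu>1$. For static short-range potentials, asymptotic completeness is due to Enss \cite{Ens} for three particles and to Sigal and Soffer \cite{SiSo} for any number; see also \cite{Gra,Yaf}. For periodic potentials the two-body problem was solved by Yajima \cite{Yaj1} (see also \cite{How}). We shall use the following form of that result.

\begin{theorem}[{\cite{Yaj1,KiYa,YaKi}}]
\label{theorem_two}
Let $V(t,y)$ be $1$-periodic in $t$ and satisfy \eqref{symbol} below. Let $u(t,s)$ be the propagator of $-\Delta+V(t,y)$ on $L^2(\R^d)$. Then the strong limits of $u(0,t)e^{it\Delta}$ as $t\to\pm\infty$ exist, and their ranges equal the orthogonal complement of the eigenvectors of $u(1,0)$.
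\end{theorem}

Much less is known for three particles. Korotyaev \cite{Kor} and Nakamura \cite{Nak} obtained completeness by Faddeev's method, which requires faster decay than $\mu>1$. Small potentials are treated in \cite{Yaj2}. M{\o}ller and Skibsted \cite{MoSk} proved the limiting absorption principle for the $N$-body Floquet Hamiltonian. Adachi \cite{Ada} proved Mourre and minimal velocity estimates for $N=3$, and pointed out that completeness for general short-range decay is unsolved even in this case. Recently Skibsted \cite{Ski} showed that all channel wave operators exist and that their ranges span the states of finite asymptotic energy; he lists completeness for $N\ge3$ as an open problem. The obstacle is that energy is not conserved, so the system might accelerate indefinitely through an infinite sequence of collisions.

We solve the three-body problem in dimensions $d\ge2$ for the following class of potentials.

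\begin{assumption}
\label{assumption_A}
Each $V_a\in C^\infty(\R\times\R^d)$ is real-valued, and there is $\mu>1$ such that, for all $k$ and $\alpha$,
\begin{align}
\label{symbol}
|\partial_t^k\partial_y^\alpha V_a(t,y)|\le C_{k\alpha}\<y\>^{-\mu-|\alpha|}.
\end{align}
\end{assumption}

This covers the AC Stark model with a smooth field and with $v_a$ a symbol of order $-\mu$. The pairs may have infinitely many bound states, as well as eigenvalues or resonances at thresholds.

Let $U(t,s)$ be the propagator of $H(t)$ on $L^2(X)$, let $U_a(t,s)$ be that of $H_a(t)=-\Delta+V_a(t,x^a)$, and put $U_0(t,s)=e^{i(t-s)\Delta}$. Then $U_a(t,s)=U^a(t,s)\otimes e^{i(t-s)\Delta_{x_a}}$ with a two-body propagator $U^a$. If the potentials are $1$-periodic, we set $P_a=P^a\otimes 1$, where $P^a$ projects onto the closed span of the eigenvectors of $U^a(1,0)$, and $P_0=1$. We write $\cH_{\mathrm c}$ and $\cH_{\mathrm{ac}}$ for the continuous and absolutely continuous subspaces of $U(1,0)$.

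Our main result is the following.

\begin{theorem}
\label{theorem_1}
Let $d\ge2$, and let the $V_a$ satisfy Assumption \ref{assumption_A} and be $1$-periodic in $t$. Then the wave operators
$$
W_a^\pm=\mathop{\mathrm{s\text{-}lim}}_{t\to\pm\infty}U(0,t)U_a(t,0)P_a,\qquad a\in\cP\cup\{0\},
$$
exist, their ranges are mutually orthogonal, and
$$
\bigoplus_{a\in\cP\cup\{0\}}\Ran W_a^\pm=\cH_{\mathrm c}=\cH_{\mathrm{ac}}.
$$
\end{theorem}

In particular, no state escapes to infinite kinetic energy. We deduce Theorem \ref{theorem_1} from a quantitative form of asymptotic clustering, which needs no periodicity.

\begin{theorem}
\label{theorem_2}
Let $d\ge2$ and let the $V_a$ satisfy Assumption \ref{assumption_A}. There exist $\ep,C>0$ with the following property. For all $\varphi\in\cS(X)$ and $T\ge1$ there are $f_a\in L^2(X)$, $a\in\cP\cup\{0\}$, such that
$$
\sup_{t\ge T}\Big\|U(t,0)\varphi-\sum_{a\in\cP\cup\{0\}}U_a(t,T)f_a\Big\|
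\le\norm{\one_{\{|x|\le CT^{1-\ep}\}}U(T,0)\varphi}+C_\varphi T^{-\ep}.
$$
\end{theorem}

We do not treat four or more particles, the case $d=1$, or potentials with local singularities. Because we assume smoothness, Theorem \ref{theorem_1} does not contain the results of \cite{Kor,Nak}; what it removes is the need for fast decay.

The starting point is the method of Mizutani \cite{Miz} and Bouclet and Mizutani \cite{BoMi}. There the Duhamel term is bounded by a product of two space-time $L^2$ norms. Only a weighted bound is asked of the perturbed flow, and all finer information comes from the free flow. For us, long-lived states of a pair obstruct such a bound near a collision. However, it holds for fast pairs outside a small core, with a tiny polynomial loss (Lemma \ref{lemma_exterior}). On the free side, a wave aimed at one collision is narrow in momentum, so for $d\ge2$ it mostly misses the cores of the other pairs (Lemma \ref{lemma_gain}). The gain exceeds the loss. An aimed wave can therefore be traced back to the initial time, where it is far from the data. This shows that late collisions are improbable.

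Several other ingredients have precedents. Incoming and outgoing decompositions are due to Enss \cite{Ens}, and cutoffs adapted to the collision planes to Graf and Yafaev \cite{Gra,Yaf}. Lemma \ref{lemma_high} is an analogue of Bourgain's $t^\ep$ bound on tori \cite{Bou}. Lemmas \ref{lemma_exterior} and \ref{lemma_gain} are in the spirit of resolvent bounds away from trapping \cite{DaVa} and of the diffractive gain for non-focusing waves \cite{MeWu}, respectively.
\\\\
\noindent{\it Notation}. We write $\norm{\cdot}$ for the $L^2$ norm and the operator norm, $\norm{\cdot}_{L^q_I}$ for the norm of $L^q(I;L^2(X))$, and $p=-i\nabla$. We may assume $\mu\le2$, and we put
$$
\rho_a=\<x^a\>^{-\mu/2},\qquad I_a(t)=H(t)-H_a(t).
$$
We fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and set $\bchi=1-\chi$. Let
$$
\theta=\frac{\mu-1}{100},\qquad \delta=\frac{\theta(\mu-1)}{64d},
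$$
and let $\ep>0$ be small enough in terms of $d$ and $\mu$. To a large time $T$ we attach the scales
\begin{align}
\label{scales}
D=D_T=T^{1-\ep},\qquad R=T^{\ep},\qquad \eta=T^{-\theta},\qquad L=T^{2\delta}.
\end{align}
Constants in $\lesssim$ are independent of $T$. In a factor $T^{C\ep}$, the number $C$ depends only on $d$. A vector or operator is \emph{negligible} if its norm is $O(T^{-M})$ for all $M$.

Let $S(\ell_1,\ell_2)$ be the class of $T$-dependent symbols with $|\partial_x^\alpha\partial_\xi^\beta q|\le C_{\alpha\beta}\ell_1^{-|\alpha|}\ell_2^{-|\beta|}$. We use $S(L,R^{-1})$ and $S_T:=S(T^{9/10},T^{-1/10})$. After a dilation these are the usual semiclassical classes with $h=(\ell_1\ell_2)^{-1}$, so the following facts hold \cite[Chapter 4]{Zwo}.
\begin{itemize}
\item The Weyl quantization $\Op(q)$ is uniformly bounded.
\item Up to a negligible error, $\Op(q)\Op(q')$ has a symbol of the same class supported in $\supp q\cap\supp q'$. It is negligible if $qq'=0$.
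\item Up to a negligible error, $\Op(q)=\Op^r(q')$ with $q'$ of the same class and $\supp q'\subset\supp q$. Here $\Op^r(q')$ has the kernel $(2\pi)^{-n}\int e^{i(x-y)\cdot\xi}q'(y,\xi)d\xi$ on $\R^n$.
\end{itemize}
We also use the exact identity
\begin{align}
\label{Egorov}
U_0(t,s)\Op(q)U_0(s,t)=\Op\big(q(x-2(t-s)\xi,\xi)\big).
\end{align}
For $|t-s|\le T$ this change of variables preserves $S_T$.\\

Section \ref{section_method} contains two perturbation lemmas and Section \ref{section_smoothing} the smoothing estimates. Theorems \ref{theorem_1} and \ref{theorem_2} are proved in Section \ref{section_proof}. Every statement proved for $U$ applies also to $U_a$, since two of the potentials may be zero.

\section{A perturbation method}
\label{section_method}
We call a bounded operator $A$ \emph{$U$-smooth on an interval $I$ with bound $\alpha$} if $\norm{AU(t,0)f}_{L^2_I}\le\alpha\norm f$ for all $f\in L^2(X)$. The first lemma is the bilinear Duhamel argument of \cite{BoMi,Miz}, stated for an approximate solution.

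\begin{lemma}
\label{lemma_Duhamel}
Let $A_j$ be $U$-smooth on $I$ with bound $\alpha_j$. If $(i\partial_t-H(t))u=\sum_jA_j^*g_j+F$ on $I$, then
$$
\norm{u(t)-U(t,s)u(s)}\le\sum_j\alpha_j\norm{g_j}_{L^2_I}+\norm F_{L^1_I},\qquad s,t\in I.
$$
\end{lemma}

\begin{proof}
For $f(r)=U(r,t)f$ we have
$$
\<u(t)-U(t,s)u(s),f\>=-i\int_s^t\Big(\sum_j\<g_j(r),A_jf(r)\>+\<F(r),f(r)\>\Big)dr.
$$
Apply the Cauchy--Schwarz inequality and take the supremum over $\norm f=1$.
\end{proof}

The following seminorm measures how far a state is from evolving freely after time $s$:
$$
n_s(w)=\max_{\widetilde U\in\{U\}\cup\{U_a\}_{a\in\cP}}\ \sup_{t\ge s}\norm{(\widetilde U(t,s)-U_0(t,s))w}.
$$
By unitarity and the group law,
\begin{align}
\label{seminorm}
n_s(w)\le2\norm w,\qquad n_t(U_0(t,s)w)\le2n_s(w)\quad(t\ge s).
\end{align}

\begin{lemma}
\label{lemma_compare}
Let $a\in\cP$ and let $(i\partial_t-H_a(t))u=F$ on an interval $I\subset[1,\infty)$. Suppose that
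\begin{align}
\label{compare_1}
n_t(F(t))+\norm{I_a(t)u(t)}\lesssim t^{-1-\delta/2},\qquad t\in I.
\end{align}
For $s\le t$ in $I$ put $e(t,s)=-i\int_s^tU_0(t,r)F(r)dr$. Then $n_t(e(t,s))\lesssim s^{-\delta/2}$ and
\begin{align}
\label{compare_2}
\norm{u(t)-\widetilde U(t,s)u(s)-e(t,s)}\lesssim s^{-\delta/2},\qquad\widetilde U\in\{U,U_a\}.
\end{align}
In particular, $\norm{(U(t,s)-U_a(t,s))u(s)}\lesssim s^{-\delta/2}$.
\end{lemma}

\begin{proof}
The bound for $n_t(e(t,s))$ follows from \eqref{seminorm}. Next write Duhamel's formula for $U_a$ with source $F$, and for $U$ with source $F-I_au$. Dropping $I_au$ and replacing $\widetilde U(t,r)F(r)$ by $U_0(t,r)F(r)$ costs at most the integral of \eqref{compare_1} over $[s,t]$.
\end{proof}

The point is that $\norm{F(t)}$ need not be integrable.

\section{Smoothing effects}
\label{section_smoothing}
We first show that high momenta are produced very slowly.

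\begin{lemma}
\label{lemma_high}
For every $M$ there is $C_M$ such that, for $0<h\le1$ and $s,t\in\R$,
$$
\norm{\one_{\{|p|\ge C_M/h\}}U(t,s)\one_{\{|p|\le1/h\}}}\le C_M\<t-s\>h^M.
$$
\end{lemma}

\begin{proof}
Call a real function $m\in C^\infty(X)$ \emph{adapted} if it vanishes near $0$, $\nabla m$ has compact support, and $\nabla_{\xi^b}m$ vanishes near $\{\xi^b=0\}$ for each $b\in\cP$. For $K\ge1$ fix a real $m_{b,K}\in C_0^\infty(\{\xi^b\ne0\})$ equal to $1$ on $\{|\xi^b|\ge1/K,\ |\xi|\le K\}$. Let $I$ be the interval between $s$ and $t$, let $f$ be a solution of \eqref{equation} of norm one, and put
$$
N_K=\sum_{b\in\cP}\norm{\rho_bm_{b,K}(hp)f}_{L^2_I}^2.
$$
For given $M$ we use only finitely many adapted functions $m$. We assume that the Fourier transform of $f(s)$ is supported in $|\xi|\le c_M/h$, with $c_M$ so small that $m(hp)f(s)=0$ for all of them.

Let $m$ be adapted, let $g(x)$ be real and bounded with all its derivatives, and put $A=m(hp)g\,m(hp)$. We apply the semiclassical calculus with the order function $\rho_b^2$. Every term in the expansion of $[V_b,A]$ contains a derivative of $m$ in $\xi^b$. Hence $\norm{\rho_b^{-1}[V_b,A]\rho_b^{-1}}\lesssim h$, and for some $K'=K'(m)$ the commutator changes by $O(h^\infty)$ when multiplied on both sides by $m_{b,K'}(hp)$. Thus
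\begin{align}
\label{high_1}
\sum_b\int_I|\<[V_b,A]f,f\>|\,dr\lesssim hN_{K'}+|I|h^{2M}.
\end{align}
Since $\partial_r\<Af,f\>=\<i[H,A]f,f\>$, the choice $g=1$ gives
\begin{align}
\label{high_2}
\norm{m(hp)f}_{L^\infty_I}^2\lesssim hN_{K'}+|I|h^{2M}.
\end{align}

Suppose now that $m$ has compact support in $\{\xi^a\cdot e>0\}$ for a unit vector $e\in\R^d$. Take $g=\int_{-\infty}^{x^a\cdot e}\<r\>^{-\mu}dr$. With $G=\<x^a\cdot e\>^{-\mu/2}\ge\rho_a$ and $u=m(hp)f$,
$$
\<i[-\Delta,A]f,f\>=2\<e\cdot p^aGu,Gu\>\ge ch^{-1}\norm{Gu}^2-O(h^\infty).
$$
Integrating over $I$ and using \eqref{high_1} and \eqref{high_2}, we get
\begin{align}
\label{high_3}
\norm{\rho_am(hp)f}_{L^2_I}^2\lesssim h^2N_{K'}+|I|h^{2M}.
\end{align}

Every point $\zeta$ with $\zeta^a\ne0$ has a neighborhood on which some such $m$ equals $1$. Indeed, by \eqref{Jacobi}, $\zeta^b=0$ for at most one pair $b$. If there is one, take $m=\chi(|\xi^b|/r)\chi(|\xi_b-\zeta_b|/r)$ with $r$ small; otherwise take any small bump. Hence $m_{a,K}$ is a finite sum $\sum_j\nu_jm_j$, with $\nu_j\in C_0^\infty(X)$ and $m_j$ as in \eqref{high_3}. As $\rho_a\nu_j(hp)\rho_a^{-1}$ is uniformly bounded, for each $K$ there is $K'$ such that
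$$
N_K\lesssim h^2N_{K'}+|I|h^{2M}.
$$
We iterate $M$ times and finish with the trivial bound $N_{K'}\lesssim|I|$. This gives $N_K\lesssim|I|h^{2M}$.

Finally choose a positive function $\kappa$, smooth on $X\setminus\{0\}$ and homogeneous of degree one, which equals $|\xi_b|$ in a conic neighborhood of $\{\xi^b=0\}$ for each $b$. Then $m=\bchi(\kappa)$ is adapted and equals $1$ outside a ball. The lemma follows from \eqref{high_2} after rescaling $h$.
\end{proof}

We say that $f$ is \emph{localized at time $s\ge1$} if
$$
\norm{|x|f}\le Cs^{1+\ep},\qquad\norm{\<s^{-\ep/2}p\>^Mf}\le C_M\quad\text{for all }M.
$$
In that case $U(t,s)f$ is localized at time $t$ for all $t\ge s$, with constants independent of $s$ and $t$. For the momentum bounds, apply Lemma \ref{lemma_high} with dyadic $1/h\ge t^{\ep/2}$ and sum. The position bound then follows from $i[H,x]=2p$. In particular $\bchi(2t^{-\ep}|p|)U(t,s)f=O(t^{-\infty})$ in every Sobolev norm.

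Next comes the smoothing estimate for the interacting flow. For $a\in\cP$ and $K\ge1$ put
\begin{align*}
z_K(x)&=\prod_{b\ne a}\bchi(K|x^b|/D),\qquad M_K(\xi)=\bchi(KR|\xi^a|)\,\chi\big(|\xi|/(KR)\big),\\
Q_{a,K}&=\bchi(K|x^a|/L)\,z_K(x)\,M_K(p).
\end{align*}

\begin{lemma}
\label{lemma_exterior}
For each fixed $K$, the operator $\rho_aQ_{a,K}$ is $U$-smooth on $[0,T]$ with bound $O(T^{C\ep})$.
\end{lemma}

\begin{proof}
Let $f$ be a solution of norm one and put $N_K=\norm{\rho_aQ_{a,K}f}_{L^2_{[0,T]}}^2$. We work in $S(L,R^{-1})$. Split $M_K$ into $O(\log T)$ real symbols $m(\xi)$ of this class. Each is supported in a set $\{|\xi^a-ke|\le k/10\}$, where $|e|=1$ and $k\gtrsim R^{-1}$. For one such piece define
$$
\phi_\pm=\pm e\cdot x^a+\tfrac12|x^a|,\qquad \Phi(r)=\int_0^{\max(r,0)}\tau^{-\mu}\,\bchi(4K\tau/L)^2d\tau,
$$
and
$$
G=z_K\Phi'(\phi_\pm)^{1/2},\qquad A=m(p)\,z_K^2\,\Phi(\phi_\pm)\,m(p),\qquad u=m(p)f.
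$$
Then $0\le\Phi\lesssim L^{1-\mu}$. Both $G$ and $z_K^2\Phi(\phi_\pm)$ belong to $S(L,R^{-1})$ and are supported in $|x^a|\ge L/(6K)$. On the set $\{\pm e\cdot x^a\ge0,\ |x^a|\ge L/K\}$ we have $G\gtrsim\rho_az_K$. It therefore suffices to estimate $Gu$ for both signs.

Since $|\nabla z_K|\lesssim D^{-1}$,
$$
\<i[-\Delta,A]f,f\>=2\,\mathrm{Re}\<\nabla\phi_\pm\cdot p\,Gu,Gu\>+O(R/D).
$$
Up to a negligible error, the Fourier transform of $Gu$ is supported in $|\xi^a-ke|\le k/5$. Hence
\begin{align*}
\pm2\,\mathrm{Re}\<\nabla\phi_\pm\cdot p\,Gu,Gu\>
&\ge2\<e\cdot p^aGu,Gu\>-\norm{p^aGu}\norm{Gu}\\
&\ge\tfrac25k\norm{Gu}^2-O(T^{-\infty}).
\end{align*}

For $b\ne a$ we have $\norm{AV_b}\lesssim D^{-\mu}\le T^{-1}$. For the pair $a$, let $K'=100K$. By \eqref{symbol}, $\bchi(K'|x^a|/L)V_a\in S(L,R^{-1})$. So $AV_a=Q_{a,K'}^*AV_aQ_{a,K'}$ up to a negligible error. Moreover $\norm{\rho_a^{-1}m(p)\rho_a}\lesssim R$, and therefore $\norm{\rho_a^{-1}AV_a\rho_a^{-1}}\lesssim R^2L^{1-\mu}$. This gives
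$$
|\<[V_a,A]f,f\>|\lesssim R^2L^{1-\mu}\norm{\rho_aQ_{a,K'}f}^2+O(T^{-\infty}).
$$
We integrate $\partial_t\<Af,f\>$ over $[0,T]$, note that $TR/D=T^{2\ep}$, and sum over the pieces and signs. The result is
$$
N_K\lesssim T^{C\ep}\big(1+L^{1-\mu}N_{100K}\big).
$$
For small $\ep$, $T^{C\ep}L^{1-\mu}$ is a negative power of $T$. Since $N_K\le T$ for every $K$, finitely many iterations give $N_K\lesssim T^{C\ep}$.
\end{proof}

We turn to the free flow, starting with a standard propagation bound.

\begin{lemma}
\label{lemma_phase}
Let $\pi$ be an orthogonal projection in $\R^n$ and let $\sigma\ge T^{-1/10}$. Let $q\in S_T$ be such that, on $\supp q$, $|\xi|\le2R$ and $|\pi(y+2\tau\xi)|\ge\sigma(T+\tau)$ for all $\tau\ge0$. Then
$$
\norm{\one_{\{|\pi x|\le\sigma t/2\}}e^{i(t-T)\Delta}\Op^r(q)}\le C_Mt^{-M},\qquad t\ge T,\ M\ge0.
$$
\end{lemma}

\begin{proof}
Put $\tau=t-T$. The kernel is a constant times $\int e^{i((x-y)\cdot\xi-\tau|\xi|^2)}q(y,\xi)d\xi$. For $|\pi x|\le\sigma t/2$, the gradient of the phase has length $r=|x-y-2\tau\xi|\ge t^{9/10}/2$. Each integration by parts gains $T^{1/10}r^{-1}+\tau r^{-2}\lesssim r^{-8/9}$. So the kernel is bounded by $C_M\int_{|\xi|\le2R}(t^{9/10}+r)^{-M}d\xi$ for every $M$, and Schur's test applies.
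\end{proof}

Let $\Sigma=\{x\ |\ |x^c|\ge D\text{ for all }c\in\cP\}$ be the region where all particles are far apart. On $\Sigma$ write $\xi^b=\xi^b_\parallel\,x^b/|x^b|+\xi^b_\perp$ with $\xi^b_\perp\perp x^b$. The points \emph{aimed at a collision of $b$} form the set
$$
\Sigma_b=\{(x,\xi)\ |\ x\in\Sigma,\ |\xi|\le2R,\ \xi^b_\parallel\le2\eta,\ |\xi^b_\perp|\le2\eta\}.
$$
For $(x,\xi)\in\Sigma_b$, $0\le\tau\le T$ and $T$ large, the backward ray $y^b=x^b-2\tau\xi^b$ has a component at least $D-4\eta T$ along $x^b$. Its orthogonal component is at most $4\eta T$. Hence
\begin{align}
\label{backward}
|y^b|\ge\frac{3D}4,\qquad\Big|\frac{y^b}{|y^b|}-\frac{x^b}{|x^b|}\Big|\lesssim R\eta.
\end{align}
The next lemma improves \eqref{free} by a power of $T$. This is where $d\ge2$ is essential.

\begin{lemma}
\label{lemma_gain}
Let $c\ne b$ and let $q\in S_T$ be supported in $\Sigma_b\cap\{|\xi^c|\ge(16R)^{-1}\}$. If $w(t)=U_0(t,T)\Op(q)f$ with $\norm f=1$, then
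$$
\norm{\rho_cw}_{L^2_{[0,T]}}+\norm{\rho_c\nabla w}_{L^2_{[0,T]}}\lesssim T^{C\ep}L^{-2}.
$$
\end{lemma}

\begin{proof}
The components of $R^{-1}\nabla w$ have the same form as $w$, so we only treat $w$. Put $\ell=\eta^{-1/(4d)}$ and $m(\xi)=\bchi(32R|\xi^c|)\chi(|\xi|/(2R))$. Then $w-m(p)w$ is negligible. Applying \eqref{free} in the variable $x^c$ with $s=(\mu+1)/4$, we obtain
\begin{align}
\label{gain_1}
\norm{\one_{\{|x^c|\ge\ell\}}\rho_cw}_{L^2_{[0,T]}}\lesssim R^{1/2}\ell^{-(\mu-1)/4}=R^{1/2}L^{-2}.
\end{align}

For the region $|x^c|\le\ell$, let $\{\omega\}$ be a maximal $\eta/2$-separated subset of the unit sphere of $\R^d$. Let $\{\gamma_\omega\}$ be a partition of unity subordinate to the caps of radius $\eta$, with derivatives $O(\eta^{-|\alpha|})$. As $d\ge2$, we can choose unit vectors $\nu_\omega\perp\omega$. Set
$$
w_\omega(t)=U_0(t,T)\,m(p)\,\chi\Big(\frac{|p^b\cdot\nu_\omega|}{4R\eta}\Big)\gamma_\omega\Big(\frac{x^b}{|x^b|}\Big)\bchi\Big(\frac{2|x^b|}D\Big)\Op(q)f.
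$$
All these cutoffs belong to $S_T$, and $|\xi^b\cdot\nu_\omega|\le4R\eta$ on the support of $\gamma_\omega q$. Hence $w-\sum_\omega w_\omega$ is negligible. Clearly $\sum_\omega\norm{w_\omega(T)}^2\lesssim1$.

By \eqref{Egorov} and \eqref{backward}, for $0\le t\le T$ the function $w_\omega(t)$ is negligible outside the cone $\big|x^b/|x^b|-\omega\big|\le CR\eta$. These cones overlap at most $O(R^{d-1})$ times. Consequently
\begin{align}
\label{gain_2}
\norm{\one_{\{|x^c|\le\ell\}}w}^2_{L^2_{[0,T]}}\lesssim R^{d-1}\sum_\omega\norm{\one_{\{|x^c|\le\ell\}}w_\omega}^2_{L^2_\R}+O(T^{-\infty}).
\end{align}

Fix $\omega$ and $\xi_c$. By \eqref{Jacobi}, $\xi^b=\alpha_{cb}\xi^c+\beta_{cb}\xi_c$ with $\alpha_{cb}\ne0$. As a function of $\xi^c$, the Fourier transform of $w_\omega(T)$ is therefore supported in a slab $E\subset\R^d$ of width $O(R\eta)$, and in $(32R)^{-1}\le|\xi^c|\le4R$. The part of the sphere $\{|\xi^c|=k\}$ lying in $E$ has area $O(k^{d-1}(R\eta/k)^{1/2})$. For $g\in L^2(\R^d)$ with such a Fourier support, Plancherel's theorem in $t$ and the Cauchy--Schwarz inequality on the spheres give, for every $y\in\R^d$,
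$$
\int_\R|e^{it\Delta}g(y)|^2dt=c_d\int_0^\infty\Big|\int_{|\zeta|=k}e^{iy\cdot\zeta}\widehat g(\zeta)\,dS(\zeta)\Big|^2\frac{dk}k\lesssim T^{C\ep}\eta^{1/2}\norm g^2.
$$
We integrate over $|y|\le\ell$ and over $\xi_c$. This bounds \eqref{gain_2} by $T^{C\ep}\ell^d\eta^{1/2}=T^{C\ep}\eta^{1/4}$. Since $\eta^{1/8}\le L^{-2}$, the lemma follows from this and \eqref{gain_1}.
\end{proof}

\section{Proof of Theorems \ref{theorem_1} and \ref{theorem_2}}
\label{section_proof}
We first combine the two smoothing estimates to trace an aimed wave backward in time.

\begin{proposition}
\label{proposition_back}
If $q\in S_T$ is supported in $\Sigma_b$, then
$$
\sup_{0\le s\le T}\norm{\one_{\{|x^b|\le D/2\}}U(s,T)\Op(q)}\lesssim T^{-\delta}.
$$
\end{proposition}

\begin{proof}
By a partition of unity we may assume that each pair $c\ne b$ is of one of two kinds: \emph{fast}, meaning $|\xi^c|\ge(16R)^{-1}$ on $\supp q$, or \emph{slow}, meaning $|\xi^c|\le(8R)^{-1}$ there. Let $w(t)=U_0(t,T)\Op(q)f$ with $\norm f=1$ and $0\le t\le T$. A slow pair moves by at most $D/4$ in time $T$. So by \eqref{Egorov} and \eqref{backward}, $w$ and $\nabla w$ are negligible on $\{|x^c|\le D/2\}$ if $c=b$ or if $c$ is slow.

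By \eqref{Jacobi} there is $c_0>0$ such that $|x^b|\ge D/2$ and $|x^c|\le2c_0D$ imply $|x^{c'}|\ge c_0D$ for both pairs $c'\ne c$. We remove the cores by setting
$$
u=w\prod_{c\ \mathrm{fast}}\Theta_c,\qquad\Theta_c=\bchi(|x^c|/L).
$$
Then $u(T)-w(T)$ is negligible, and
$$
(i\partial_t-H(t))u=\sum_{c\ \mathrm{fast}}E_c+O_{L^2}(D^{-\mu}),\qquad
E_c=\Big([\Delta,\Theta_c]-\Theta_cV_c\,\chi\Big(\frac{|x^c|}{c_0D}\Big)\Big)w.
$$
The coefficients in $E_c$ belong to $S(L,R^{-1})$. Up to a negligible error, $E_c$ is supported where $|x^c|\ge L$ and $|x^{c'}|\ge c_0D$ for $c'\ne c$. Likewise its momenta satisfy $|\xi^c|\ge(32R)^{-1}$ and $|\xi|\le4R$. Hence, for a large fixed $K$,
$$
E_c=(\rho_cQ_{c,K})^*\rho_c^{-1}E_c+O_{L^2}(T^{-\infty}).
$$
Moreover $|\rho_c^{-1}E_c|\lesssim L\rho_c(|w|+|\nabla w|)$, because $\mu\le2$. Lemmas \ref{lemma_Duhamel}, \ref{lemma_exterior} and \ref{lemma_gain} now give
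$$
\norm{u(s)-U(s,T)\Op(q)f}\lesssim T^{C\ep}L^{-1}+TD^{-\mu}\lesssim T^{-\delta}.
$$
Since $u(s)$ is negligible on $\{|x^b|\le D/2\}$, the proof is complete.
\end{proof}

It follows that the part of a localized solution lying in $\Sigma$ evolves freely at all later times.

\begin{proposition}
\label{proposition_free}
Let $\widetilde U$ be $U$ or one of the $U_a$. Let $f$ be localized at time $s$ and let $T\ge s^{1+\theta}$. If $q\in S_T$ is supported in $\{x\in\Sigma\}$, then
$$
n_T\big(\Op(q)\widetilde U(T,s)f\big)\lesssim T^{-\delta}.
$$
\end{proposition}

\begin{proof}
The vector $\psi=\widetilde U(T,s)f$ is localized at time $T$, so we may assume $|\xi|\le2R$ on $\supp q$. Put $\kappa_b=\chi(\xi^b_\parallel/\eta)\chi(|\xi^b_\perp|/\eta)$ and $q_0=q\prod_b(1-\kappa_b)$. Then $q=q_0+\sum_bq_b$, where all terms belong to $S_T$ and $q_b$ is supported in $\Sigma_b$. By the adjoint of Proposition \ref{proposition_back}, applied to $\widetilde U$ and $\overline{q_b}$,
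$$
\norm{\Op(q_b)\psi}\lesssim T^{-\delta}+\norm{\one_{\{|x|\ge D/2\}}f}\lesssim T^{-\delta}+s^{1+\ep}T^{\ep-1}\lesssim T^{-\delta}.
$$

On $\supp q_0$, for each $b$, either $\xi^b_\parallel\ge\eta$ or $|\xi^b_\perp|\ge\eta$. Thus $|\xi^b|\ge\eta$, and the angle $\vartheta$ between $\xi^b$ and $-x^b$ satisfies $\sin(\vartheta/2)\ge\eta/(4R)$. For $\tau\ge0$ and large $T$ this yields
$$
|x^b+2\tau\xi^b|\ge\sin(\vartheta/2)\,(|x^b|+2\tau|\xi^b|)\ge\eta^3(T+\tau).
$$
We replace $\Op(q_0)$ by $\Op^r(q_0')$, with a negligible error. Duhamel's formula and Lemma \ref{lemma_phase} then give
\begin{align*}
n_T(\Op^r(q_0')\psi)&\le\sum_b\int_T^\infty\norm{V_b(t)U_0(t,T)\Op^r(q_0')\psi}\,dt\\
&\lesssim\eta^{-3\mu}T^{1-\mu}\le T^{-\delta}.
\end{align*}
Together with \eqref{seminorm}, this proves the proposition.
\end{proof}

It remains to treat the regions where exactly one pair is close. Put $\Lambda=8/\min|\beta_{ab}|$. By \eqref{Jacobi}, for every $r>0$,
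\begin{align}
\label{tube}
|x^a|\le4r\ \text{ and }\ |x_a|\ge\Lambda r\quad\Longrightarrow\quad|x^b|\ge4r\ \text{ for }b\ne a.
\end{align}
We define two symbols in $S_T$ which depend only on $(y,k)=(x_a,\xi_a)$:
$$
G^+=\bchi\Big(\frac{|y|}{5\Lambda D}\Big)\bchi\Big(\frac{R|k|}\Lambda\Big)\bchi\Big(1+\frac{2y\cdot k}{|y||k|}\Big),\qquad
G^-=\bchi\Big(\frac{|y|}{5\Lambda D}\Big)-G^+.
$$
On $\supp G^+$ we have $|y|\ge5\Lambda D$, $|k|\ge\Lambda/R$ and $y\cdot k\ge0$. On $\supp G^-$ we have $|y|\ge5\Lambda D$, and either $|k|\le2\Lambda/R$ or $y\cdot k\le|y||k|/2$. Therefore
\begin{align}
\label{plus}
|y+2(t-T)k|&\ge\Lambda T^{-\ep}t\ge\Lambda D_t&&\text{on }\supp G^+,\quad t\ge T,\\
\label{minus}
|y+2(t-T)k|&\ge\Lambda D_T\ge\Lambda D_t&&\text{on }\supp G^-,\quad0\le t\le T.
\end{align}
We set $B_a^\pm(T)=\chi(|x^a|/D)\Op(G^\pm)$.

\begin{proposition}
\label{proposition_tube}
Let $a\in\cP$, $\widetilde U\in\{U,U_a\}$, $\varphi\in\cS(X)$ and $\psi(t)=\widetilde U(t,0)\varphi$. Then
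\begin{align}
\label{tube_in}
n_T\big(B_a^-(T)\psi(T)\big)&\lesssim T^{-\delta/4},\\
\label{tube_out}
\sup_{t\ge T}\norm{(U(t,T)-U_a(t,T))B_a^+(T)\psi(T)}&\lesssim T^{-\delta/4}.
\end{align}
\end{proposition}

\begin{proof}
The vector $\psi(t)$ is localized at time $t$ for all $t\ge1$. Put
$$
T_\pm=T^{1\pm\theta},\qquad\chi_t=\chi(|x^a|/D_t),\qquad G^\pm(t)=U_0(t,T)\Op(G^\pm)U_0(T,t).
$$
We consider $u^\pm(t)=\chi_tG^\pm(t)\psi(t)$ for $t$ between $T$ and $T_\pm$. Note that $u^\pm(T)=B_a^\pm(T)\psi(T)$.

\smallskip
\noindent{\it Step 1: $u^\pm$ satisfies \eqref{compare_1}.}
By \eqref{Egorov}, the symbol of $G^\pm(t)$ belongs to $S(T^{1-\ep},T^{-\theta-\ep})\subset S_t$. By \eqref{plus} and \eqref{minus}, it is supported in $|x_a|\ge\Lambda D_t$. Since $G^\pm(t)$ acts only on $x_a$, it commutes with $\chi_t$ and with $i\partial_t-H_a(t)$. Hence
$$
F^\pm:=(i\partial_t-H_a)u^\pm=G^\pm(t)\big(i\partial_t\chi_t+[\Delta,\chi_t]\big)\psi+\chi_tG^\pm(t)I_a\psi,
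$$
where the last term is absent if $\widetilde U=U_a$. By \eqref{tube}, both this term and $I_au^\pm$ are $O(D_t^{-\mu})$. In the first term we may insert $\chi(t^{-\ep}|p|)$ in front of $\psi$, at a cost $O(t^{-\infty})$. It follows that
\begin{align}
\label{source}
F^\pm(t)=t^{-1+2\ep}\Op(q_t)\psi(t)+O_{L^2}(D_t^{-\mu}),
\end{align}
with $q_t$ bounded in $S_t$. By \eqref{tube}, $q_t$ is supported where $|x^b|\ge D_t$ for all $b\in\cP$. We apply Proposition \ref{proposition_free} with $(1,t)$ in place of $(s,T)$. This gives \eqref{compare_1}, so Lemma \ref{lemma_compare} applies to $u^\pm$. We write $e^\pm$ for the corresponding integrals.

\smallskip
\noindent{\it Step 2: the incoming part.}
By \eqref{minus},
$$
\norm{u^-(T_-)}\lesssim D_T^{-1}\norm{|x|\psi(T_-)}+O(T^{-\infty})\lesssim T^{-\theta/2}.
$$
Lemma \ref{lemma_compare} then gives $u^-(T)=e^-(T,T_-)+O(T^{-\delta/4})$ and $n_T(e^-(T,T_-))\lesssim T^{-\delta/4}$. This proves \eqref{tube_in}.

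\smallskip
\noindent{\it Step 3: the outgoing part up to time $T_+$.}
Put $f=u^+(T)$ and $g(t)=U_a(t,T)f$. For $T\le t\le T_+$, the bound \eqref{tube_out} is the last assertion of Lemma \ref{lemma_compare}. It remains to estimate $(U(t,T_+)-U_a(t,T_+))g(T_+)$ for $t\ge T_+$. We split $g(T_+)$ by means of $\widetilde\chi_t=\chi(|x^a|/(2D_t))$.

Since $(1-\widetilde\chi_{T_+})u^+(T_+)=0$, \eqref{compare_2} shows that
$$
(1-\widetilde\chi_{T_+})g(T_+)=i\int_T^{T_+}U_0(T_+,r)Z_rF^+(r)\,dr+O(T^{-\delta/2}),
$$
where $Z_r=U_0(r,T_+)(1-\widetilde\chi_{T_+})U_0(T_+,r)$. The symbol of $Z_r$ belongs to $S(T_+^{1-\ep},T_+^{-\ep})\subset S_r$. Thus $Z_rF^+(r)$ again has the form \eqref{source}. By Proposition \ref{proposition_free} and \eqref{seminorm},
$$
n_{T_+}\big((1-\widetilde\chi_{T_+})g(T_+)\big)\lesssim T^{-\delta/2}.
$$
This gives the required bound for this part of $g(T_+)$.

\smallskip
\noindent{\it Step 4: the outgoing part after time $T_+$.}
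We finally treat $\widetilde\chi_{T_+}g(T_+)$. After a negligible change of $f$, and hence of $g$, we may assume $f=\Op^r(G')\chi_T\psi(T)$. Here $G'(y,k)\in S_T$ is supported in $\supp G^+\cap\{|k|\le2R\}$. Commuting $x$ and powers of $p$ through $\Op^r(G')\chi_T$ shows that $f$ is localized at time $T$. So $g(t)$ is localized at time $t$.

Under $U_a$ the variable $x_a$ moves freely. For $t\ge T_+$ and large $T$ we have $T^{-\ep}t\ge4D_t$. Hence \eqref{plus} and Lemma \ref{lemma_phase} in $\R^d$ give
$$
\chi\big(|x_a|/(\Lambda D_t)\big)g(t)=O(t^{-\infty}),\qquad t\ge T_+,
$$
uniformly in $T$. This holds in $L^2$, and by interpolation with the momentum bounds also in $H^1$.

Let $u(t)=\widetilde\chi_tg(t)$. By \eqref{tube}, $\norm{I_au}\lesssim D_t^{-\mu}$. The source
$$
(i\partial_t-H_a)u=\big(i\partial_t\widetilde\chi_t+[\Delta,\widetilde\chi_t]\big)g
$$
has the form \eqref{source} with $g$ in place of $\psi$. Since $t\ge T^{1+\theta}$, Proposition \ref{proposition_free} applies to $U_a$ with $(T,t)$ in place of $(s,T)$. So \eqref{compare_1} holds on $[T_+,\infty)$, and Lemma \ref{lemma_compare} yields
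$$
\sup_{t\ge T_+}\norm{(U(t,T_+)-U_a(t,T_+))\widetilde\chi_{T_+}g(T_+)}\lesssim T^{-\delta/2}.
$$
This completes the proof of \eqref{tube_out}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_2}]
Let $\psi=U(T,0)\varphi$, where we may assume that $T$ is large. Define
$$
J_0=\prod_{a\in\cP}\bchi\Big(\frac{|x^a|}D\Big),\qquad
J_a=\chi\Big(\frac{|x^a|}D\Big)\bchi\Big(\frac{|x_a|}{5\Lambda D}\Big)=B_a^+(T)+B_a^-(T).
$$
By \eqref{tube} the functions $J_a$, $a\in\cP$, have disjoint supports. The function $J=1-J_0-\sum_aJ_a$ satisfies $|J|\le1$ and vanishes for $|x|\ge(10\Lambda+2)D$. Put
$$
f_a=B_a^+(T)\psi\quad(a\in\cP),\qquad f_0=J_0\psi+\sum_{a\in\cP}B_a^-(T)\psi,
$$
so that $\psi=J\psi+f_0+\sum_{a\in\cP}f_a$. Proposition \ref{proposition_free} and \eqref{tube_in} give $n_T(f_0)\lesssim T^{-\delta/4}$. The terms $f_a$ are controlled by \eqref{tube_out}. Since $U(t,T)J\psi$ has norm $\norm{J\psi}$ and $\ep\le\delta/4$, the theorem follows.
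\end{proof}

For periodic potentials we need one more known result. Let $\mathcal K=-i\partial_t+H(t)$ be the Floquet Hamiltonian on $L^2(\R/\Z;L^2(X))$. It is the self-adjoint generator of the group
\begin{align}
\label{Floquet}
(e^{-i\sigma\mathcal K}\Psi)(t+\sigma)=U(t+\sigma,t)\Psi(t).
\end{align}
The following limiting absorption principle is due to M{\o}ller and Skibsted \cite{MoSk}. See also \cite[Corollary 1.2]{Ada}, where the time derivatives are assumed to decay faster.

\begin{proposition}
\label{proposition_LAP}
Let the $V_a$ be as in Theorem \ref{theorem_1}. There is a closed countable set $\mathcal E\subset\R$ such that, for every compact interval $I\subset\R\setminus\mathcal E$ and $1/2<s\le1$,
$$
\sup_{\mathrm{Re}\,z\in I,\ \mathrm{Im}\,z\ne0}\norm{\<x\>^{-s}(\mathcal K-z)^{-1}\<x\>^{-s}}<\infty.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theorem_1}]
By time reversal it is enough to consider $t\to+\infty$.

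\smallskip
\noindent{\it Existence.} This was shown in \cite{Ski}; it also follows from the estimates above. For $W_0^+$, Cook's method applies to data whose Fourier transform is smooth and compactly supported away from the planes $\{\xi^a=0\}$.

For $a\in\cP$, let $\varphi=\phi\otimes g$, where $\phi$ is an eigenvector of $U^a(1,0)$ and $\widehat g\in C_0^\infty(\R^d\setminus\{0\})$. The orbit of $\phi$ is precompact. For large $T$ we have $G^+(y+2Tk,k)=1$ when $|y|\le2T^{9/10}$ and $k$ is near $\supp\widehat g$. By \eqref{Egorov} it follows that $(1-B_a^+(T))U_a(T,0)\varphi\to0$. By density, the left side of \eqref{tube_out} with $\widetilde U=U_a$ tends to zero for all data in $L^2(X)$. Hence $U(0,t)U_a(t,0)\varphi$ is Cauchy. Such $\varphi$ span a dense subspace of $\Ran P_a$, so $W_a^+$ exists.

\smallskip
\noindent{\it Orthogonality.} For $a\in\cP$, the family $U_a(t,0)P_a\varphi$ is tight in $x^a$. For $b\in\cP\cup\{0\}$ with $b\ne a$, \eqref{Jacobi} and free dispersion show that $\one_{\{|x^a|\le r\}}U_b(t,0)P_b\to0$ strongly for each $r$. So the ranges are mutually orthogonal. Let $\mathcal R$ be their sum. Each $U_a(1,0)$ is absolutely continuous on $\Ran P_a$, and $U(1,0)W_a^+=W_a^+U_a(1,0)$. Therefore $\mathcal R\subset\cH_{\mathrm{ac}}$.

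\smallskip
\noindent{\it Completeness.} By Theorem \ref{theorem_two}, for each $a\in\cP$ and $g\in L^2(X)$ there is $g_0$ such that $U_a(t,0)(1-P_a)g-U_0(t,0)g_0\to0$. Hence $U(0,t)U_a(t,0)g$ converges to an element of $\mathcal R$. Letting $t\to\infty$ in Theorem \ref{theorem_2}, we obtain
\begin{align}
\label{distance}
\mathop{\mathrm{dist}}(\varphi,\mathcal R)\le\liminf_{T\to\infty}\norm{\one_{\{|x|\le CT^{1-\ep}\}}U(T,0)\varphi}
\end{align}
for $\varphi\in\cS(X)$. Both sides are $1$-Lipschitz in $\varphi$, so \eqref{distance} holds on all of $L^2(X)$.

Choose $s>1/2$ with $2s(1-\ep)<1$. Let $\Psi$ have compact spectral support for $\mathcal K$ in $\R\setminus\mathcal E$. By Proposition \ref{proposition_LAP} and the local form of Kato's theorem \cite[Theorem XIII.30]{ReSi}, $\<x\>^{-s}e^{-i\sigma\mathcal K}\Psi$ is square integrable in $\sigma$. For every $C'>0$ it follows that
\begin{align}
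\label{average}
\frac1S\int_S^{2S}\norm{\one_{\{|x|\le C'S^{1-\ep}\}}e^{-i\sigma\mathcal K}\Psi}^2d\sigma\to0\qquad(S\to\infty),
\end{align}
since the left side is $O(S^{2s(1-\ep)-1})$. As $\mathcal E$ is closed and countable, \eqref{average} extends by density to the continuous subspace of $\mathcal K$.

Now let $\varphi\in\cH_{\mathrm c}$ and put $\Psi(t)=U(t,0)\varphi$ for $0\le t<1$. Multiplication by $U(t,0)$ intertwines $1\otimes U(1,0)$ with $e^{-i\mathcal K}$, so $\Psi$ lies in the continuous subspace of $\mathcal K$. By \eqref{Floquet}, the integrand in \eqref{average} equals
$$
\int_0^1\norm{\one_{\{|x|\le C'S^{1-\ep}\}}U(t+\sigma,0)\varphi}^2dt.
$$
Taking $C'=3C$, we see that the right side of \eqref{distance} vanishes. Thus $\cH_{\mathrm c}\subset\mathcal R\subset\cH_{\mathrm{ac}}\subset\cH_{\mathrm c}$, which proves the theorem.
\end{proof}

\end{document}
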